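\documentclass[12pt]{amsproc}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\spec}{spec}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\Sn}{\mathfrak S_n}

\title{Can one describe the quantum entropy cone?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that strong subadditivity and weak monotonicity do not generate all linear inequalities for the von Neumann entropy. This answers a question of Pippenger. Every balanced inequality for the Shannon entropy of $r$ random variables becomes, after addition of an explicit correction term, an unconstrained inequality for quantum states on $2r$ parties. It follows that the quantum entropy cone is not polyhedral for eight or more parties, and that membership in the quantum entropy cones is undecidable.
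\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This article is about the relations among the entropies of the parts of a quantum system. We begin with some notation. Hilbert spaces are finite-dimensional, logarithms are to base $2$, and $[N]=\{1,\dots,N\}$. If $\rho$ is a state and $A$ is a subsystem, then $\rho_A$ is the reduced state and $S(A)=-\Tr\rho_A\log\rho_A$. As usual,
\begin{gather*}
S(A|B)=S(AB)-S(B),\qquad I(A:B)=S(A)-S(A|B),\\
I(A:B|C)=S(A|C)-S(A|BC).
\end{gather*}
A state on $A_1\otimes\dots\otimes A_N$ has an \emph{entropy vector} $(S(A_\alpha))_{\alpha\subseteq[N]}$, where $A_\alpha=\bigotimes_{i\in\alpha}A_i$. The closure of the set of these vectors, over all states in all dimensions, is a convex cone $\cQ_N$, the \emph{quantum entropy cone} \cite{Pip}. Allowing only diagonal states, that is, random variables with finitely many values, gives the closed convex cone $\cC_N\subseteq\cQ_N$ of \emph{almost entropic} vectors.

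By the theorem of Lieb and Ruskai \cite{LR}, every $s\in\cQ_N$ satisfies strong subadditivity and weak monotonicity:
$$
s(\alpha)+s(\beta)\ge s(\alpha\cup\beta)+s(\alpha\cap\beta),\qquad
s(\alpha)+s(\beta)\ge s(\alpha\setminus\beta)+s(\beta\setminus\alpha).
$$
Let $\cP_N$ be the polyhedral cone defined by these inequalities and $s(\emptyset)=0$. Pippenger proved that $\cQ_N=\cP_N$ for $N\le3$ and raised the following problem.

\begin{question}[Pippenger \cite{Pip}]\label{pip}
Is $\cQ_N=\cP_N$ for all $N$? Equivalently, does every linear inequality for the von Neumann entropy follow from strong subadditivity and weak monotonicity?
\end{question}

The classical version has a negative answer. Zhang and Yeung \cite{ZY} found a new inequality in four variables, and Mat\'u\v s \cite{Mat} proved that $\cC_4$ is not polyhedral. Their arguments adjoin conditionally independent copies of random variables, which cannot be done for general quantum states. The closest quantum results are those of Linden--Winter \cite{LW} and Cadney--Linden--Winter \cite{CLW}, who proved new inequalities for states in which certain conditional mutual informations vanish exactly. These show that some boundary points of $\cP_4$ are not entropy vectors, but they do not exclude those points from the closure $\cQ_4$. The restrictions found in \cite{CDW} also concern the set before closure. Further unconstrained inequalities are known for special classes, such as stabilizer states \cite{GW,LMRW}. We know of no earlier one for arbitrary states.

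Our undecidability argument (Corollary~\ref{undec}) follows an idea of Fritz, Netzer and Thom \cite{FNT}. They bound an operator norm from above by positivity certificates and from below by finite-dimensional representations, and obtain an algorithm whenever the two bounds meet. They propose to use this backwards: a conjecture on finite-dimensional approximation can be refuted by encoding an undecidable problem, such as a word problem, in the quantity to be approximated. Kirchberg's conjecture, which was their target, was later refuted by an undecidability theorem \cite{MIP}. Question~\ref{pip} also asks whether finite-dimensional models fill out an explicit outer bound.

\begin{remark}\label{decide}
If $\cQ_N=\cP_N$ for all $N$, then one can decide whether a given integer vector lies in $\cQ_N$. By Tarski's theorem \cite{Tar}, the same conclusion holds whenever some algorithm produces from $N$ a definition of $\cQ_N$ in the first-order language of real closed fields.
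\end{remark}

Building on work with K\"uhne \cite{KY}, Yashfe encoded the word problem in the classical cones.

\begin{theorem}[Yashfe {\cite[Theorem 1]{Yas}}]\label{yashfe}
No algorithm decides, given $r$ and $h\in\mathbb Z^{2^r}$, whether $h\in\cC_r$.
\end{theorem}

To carry out the undecidability argument, we therefore have to recognize $\cC_r$ inside a quantum entropy cone. The inclusion $\cC_r\subseteq\cQ_r$ does not do this. We will use two copies of each party.

\begin{definition}
A \emph{polymatroid} on $[r]$ is a monotone submodular function $h$ on the subsets of $[r]$ with $h(\emptyset)=0$. It is \emph{tight} if $h([r]\setminus\{i\})=h([r])$ for all $i$. Its \emph{double} is the polymatroid $\widehat h$ on the $2r$ parties $L_1,\dots,L_r,R_1,\dots,R_r$ given by $\widehat h(L_\alpha R_\beta)=h(\alpha\cup\beta)$.
\end{definition}

Every double lies in $\cP_{2r}$, since it is monotone and submodular. Our first result determines which doubles of tight polymatroids lie in $\cQ_{2r}$.

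\begin{theorem}\label{embed}
Let $r\ge2$ and let $h$ be a tight polymatroid on $[r]$. Then $\widehat h\in\cQ_{2r}$ if and only if $h\in\cC_r$.
\end{theorem}

\begin{corollary}\label{undec}
No algorithm decides, given $N$ and $s\in\mathbb Z^{2^N}$, whether $s\in\cQ_N$. Hence Question~\ref{pip} has a negative answer, and no algorithm produces from $N$ a definition of $\cQ_N$ in the first-order language of real closed fields.
\end{corollary}

As $\cQ_{2r}$ is a closure, Theorem~\ref{embed} needs an estimate that is independent of the dimensions. For a state on $L=L_1\cdots L_r$ and $R=R_1\cdots R_r$, put
$$
d(A,B)=S(A|B)+S(B|A),\qquad
e_i=I(L:R)-I(L_{[r]\setminus\{i\}}:R_{[r]\setminus\{i\}}),
$$
and
\begin{equation}\label{Delta}
\Delta=\sum_{i=1}^r\bigl(d(L_i,R_i)+e_i\bigr)-d(L,R).
\end{equation}
This is a linear function of the entropy vector, and it is nonnegative by strong subadditivity. Call a real vector $c=(c_\alpha)_{\emptyset\ne\alpha\subseteq[r]}$ \emph{balanced} if $\sum_{\alpha\ni i}c_\alpha=0$ for each $i$. The estimate, which is the main result of the article, reads as follows.

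\begin{theorem}\label{main}
Let $r\ge2$ and $k=\binom r{\lfloor r/2\rfloor}$. Suppose that $c$ is balanced and that $\sum_\alpha c_\alpha h(\alpha)\ge0$ for all $h\in\cC_r$. Then every state on $L_1\cdots L_rR_1\cdots R_r$ satisfies
$$
\sum_\alpha c_\alpha S(L_\alpha)+(k-1)\,\|c\|_1\,\Delta\ \ge\ 0 .
$$
\end{theorem}

With this estimate one can also answer Question~\ref{pip} explicitly, without Theorem~\ref{yashfe}.

\begin{theorem}\label{eight}
Every state on the eight parties $L_1,\dots,L_4,R_1,\dots,R_4$ satisfies
\begin{equation}\label{qzy}
\begin{split}
2I(L_3:L_4)\le{}& I(L_1:L_2)+I(L_1:L_3L_4)\\
&+3I(L_3:L_4|L_1)+I(L_3:L_4|L_2)+110\,\Delta,
\end{split}
\end{equation}
and this inequality fails at a point of $\cP_8$. Moreover, $\cQ_N$ is not polyhedral for any $N\ge8$.
\end{theorem}

If $\Delta=0$, then each of $L$ and $R$ carries all the correlation among the pairs $L_iR_i$. This is the setting of the no-local-broadcasting theorem of Piani, Horodecki and Horodecki \cite{PHH}, according to which such correlations are classical. Theorem~\ref{main} may be read as a stable form of that principle at the level of entropies.

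Section~\ref{sec:tests} develops rules for estimating partial traces on large tensor powers. In Section~\ref{sec:sep} we dominate an event of high probability by a separable operator of controlled trace. Section~\ref{sec:classical} uses these operators to construct random variables and proves Theorem~\ref{main}. The remaining statements are deduced in Section~\ref{sec:cones}.

\section{Lower bounds on partial traces}\label{sec:tests}

Fix a state $\rho$ on a tensor product of systems and a purification $\psi$, and put $\Psi=\psi^{\otimes n}$. From now on an \emph{operator on $A$} is a sequence of operators on $A^{\otimes n}$, defined for large $n$. We suppress the index $n$, and also the identity on other tensor factors. Asymptotic notation refers to $n\to\infty$ and may depend on $\rho$ and on the dimensions.

A \emph{test} is an operator $T$ with $0\le T\le1$ and $\langle\Psi,T\Psi\rangle\to1$. Both $(1-T)^2$ and $(1-T^{1/2})^2$ are at most $1-T$. So if $K$ is a product of a fixed number of tests and square roots of tests, then $\|K\Psi-\Psi\|\to0$, and likewise for $K^*$. In particular $KTK^*$ is again a test, and so is a product of commuting tests.

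We use the typical projections that come from Schur--Weyl duality; see \cite{CSW} for an earlier application to entropy inequalities. The symmetric group $\Sn$ permutes the factors of $A^{\otimes n}$, and we call an operator \emph{invariant} if it commutes with this action. Write $A^{\otimes n}=\bigoplus_\lambda[\lambda]\otimes\mathbb C^{m_\lambda}$, where $\lambda$ runs over the partitions of $n$ with at most $\dim A$ parts. The following facts are standard \cite{KW,CM}:
\begin{itemize}
\item $\sum_\lambda m_\lambda\le n^{O(1)}$ and $\log\dim[\lambda]=nH(\lambda/n)+O(\log n)$;
\item the weight of $\rho_A^{\otimes n}$ on the summand $\lambda$ is at most $n^{O(1)}2^{-nD(\lambda/n\|\spec\rho_A)}$.
\end{itemize}
Here $H$ is the Shannon entropy, $D$ is the relative entropy, and the spectrum is listed in decreasing order. Let $\Pi_A$ be the projection onto the summands with $\|\lambda/n-\spec\rho_A\|_1\le n^{-1/4}$.

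\begin{lemma}\label{typical}
\begin{enumerate}
\item $\Pi_A$ is an invariant test with $\Tr\Pi_A\le2^{nS(A)+o(n)}$. It commutes with all invariant operators on $A$. In particular, $\Pi_{AB}$ commutes with $\Pi_A$ and $\Pi_B$.
\item If $X\ge0$ is an invariant operator on $A$ supported in $\Pi_A$, then $\|X\|\le2^{-nS(A)+o(n)}\Tr X$.
\item $\|\Tr_A(\Pi_{AB}\Pi_B)\|\le2^{nS(A|B)+o(n)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the facts above and Pinsker's inequality, since $\Pi_A$ is the image of a central element of the group algebra. In (2), each eigenspace of $X$ for a nonzero eigenvalue is a subrepresentation of the range of $\Pi_A$, so it has dimension at least $2^{nS(A)-o(n)}$. For (3), apply (2) on $B$ to $\Tr_A(\Pi_{AB}\Pi_B)$, whose trace is at most $\Tr\Pi_{AB}$.
\end{proof}

Put $\gamma_A=\|\Pi_A\rho_A^{\otimes n}\Pi_A\|$. By part (2), $\gamma_A\le2^{-nS(A)+o(n)}$.

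\begin{lemma}\label{small}
Let $T$ and $P$ be tests on $A$, and let $G$ be a projection on $A$ with $\Tr(PGTGP)\le1/(n\gamma_A)$. Then $1-G$ is a test.
\end{lemma}

\begin{proof}
We have $\langle\Psi,G\Psi\rangle=\langle\Psi,T^{1/2}GP\Pi_A\Psi\rangle+o(1)$, and
\[
\|T^{1/2}GP\Pi_A\Psi\|^2\le\gamma_A\Tr(PGTGP)\le1/n.\qedhere
\]
\end{proof}

\begin{definition}
A positive operator $X$ \emph{has level} $a\in\R$ if $X\ge2^{na-o(n)}T$ for some test $T$.
\end{definition}

A level is only a lower bound. It is preserved under $X\mapsto KXK^*$ for $K$ as above, and levels add under tensor products of operators on disjoint systems. The next lemma describes the effect of a partial trace.

\begin{lemma}\label{contract}
If $X$ on $A$ has level $a$ and $Y$ on $AB$ has level $b$, then $\Tr_A(XY)$ has level $a+b+S(A|B)$. For trivial $B$ this says that $\Tr(XY)\ge2^{n(a+b+S(A))-o(n)}$.
\end{lemma}

\begin{proof}
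The expression $\Tr_A(XY)$ is bilinear. For $X,Y\ge0$ it equals $\Tr_A(X^{1/2}YX^{1/2})\ge0$. It is therefore monotone in each argument, and we may assume that $X$ and $Y$ are tests and $a=b=0$. Then $T=X^{1/2}YX^{1/2}$ is a test. Put
$$
\theta=(n\gamma_{AB}\Tr\Pi_B)^{-1}\ge2^{nS(A|B)-o(n)},
$$
and let $G$ be the spectral projection of $\Tr_AT$ for $[0,\theta)$. Then $\Tr_{AB}(\Pi_BGTG\Pi_B)\le\theta\Tr\Pi_B$. By Lemma~\ref{small}, applied on $AB$, the projection $1-G$ is a test. Finally $\Tr_AT\ge\theta(1-G)$.
\end{proof}

\section{Separable operators of small trace}\label{sec:sep}

An operator on $AB$ is \emph{separable} if, for each $n$, it is a finite sum of operators $a\otimes b$ with $a\ge0$ on $A^{\otimes n}$ and $b\ge0$ on $B^{\otimes n}$. For a state $\rho$ on $AB$, define
$$
F(\rho)=\inf\Bigl\{\limsup_{n\to\infty}\tfrac1n\log\Tr\Sigma\ \Big|\ \Sigma\text{ is separable and has level }0\Bigr\}.
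$$
Clearly $0\le F(\rho)\le\log\dim AB$. By rescaling, a separable operator of level $a$ and trace at most $2^{nf+o(n)}$ shows that $F(\rho)\le f-a$. By rescaling and a diagonal argument, there are a test $T$ and a separable $\Sigma\ge T$ with $\Tr\Sigma\le2^{nF(\rho)+o(n)}$. We call such a $\Sigma$ \emph{optimal}. In this section, states on $AA'BB'$ are always divided as $AA':BB'$.

\begin{proposition}\label{sep}
Every state $\rho$ on $AA'BB'$ satisfies
$$
F(\rho_{AB})\le S(AB)+I(AA':BB')-I(A':B').
$$
\end{proposition}

The quantity $F-S$ plays the role of the regularized relative entropy of entanglement. The difference of mutual informations on the right appears in the entanglement measure of Yang, Horodecki and Wang \cite{YHW}, and lower bounds for it in terms of measured relative entropies are given in \cite{BT}. The proof takes three lemmas. The first is a form of an inequality of Brand\~ao, Christandl and Yard \cite{BCY}.

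\begin{lemma}\label{grow}
$F(\rho_{AA'BB'})\le F(\rho_{A'B'})+S(A|A')+S(B|B')$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be optimal for $\rho_{A'B'}$, and let $K$ be the projection $\Pi_{AA'}\Pi_{A'}\otimes\Pi_{BB'}\Pi_{B'}$. Then $K(1_{AB}\otimes\Sigma)K$ is separable and has level $0$. Its trace is at most $\|\Tr_{AB}K\|\Tr\Sigma$, and Lemma~\ref{typical}(3) bounds the first factor.
\end{proof}

The second lemma turns an event of inverse polynomial probability into a test by overwriting a few tensor factors. Lami's blurring technique \cite{Lami} has a similar purpose. Our proof uses the familiar approximation of a product projection by Chebyshev polynomials; compare \cite{BCWZ,AKLV}. Let $\ell=\lceil n^{2/3}\rceil$. For an operator $X$ on a system $W$, put
$$
\cB(X)=\sum_{J\subseteq[n],\ |J|\le\ell}1_J\otimes\Tr_JX,
$$
where $J$ refers to the factors of $W^{\otimes n}$. There are at most $(n+1)^\ell$ summands. The map $\cB$ is positive and increases the trace of a positive operator by a factor of at most $2^{o(n)}$. If $W$ is bipartite, then $\cB$ preserves separability.

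\begin{lemma}\label{blur}
Let $\tau$ be a state on $W$, and let $E$ be a projection on $W$ with $q:=\Tr(\tau^{\otimes n}E)\ge n^{-O(1)}$. Then $\cB(E)$ has level $0$ with respect to $\tau$.
\end{lemma}

\begin{proof}
Let $\psi$ purify $\tau$ and put $\Psi=\psi^{\otimes n}$. Let $O_t$ be the projection $1-|\psi\rangle\langle\psi|$ on the $t$-th factor, and put $O_J=\prod_{t\in J}O_t$ and $O=\sum_tO_t$. The spectrum of $O$ lies in $\{0,\dots,n\}$, and its kernel is $\mathbb C\Psi$. With $C_\ell$ the Chebyshev polynomial of degree $\ell$, set
$$
p(x)=C_\ell\Bigl(\frac{n+1-2x}{n-1}\Bigr)\Big/C_\ell\Bigl(\frac{n+1}{n-1}\Bigr).
$$
The denominator is at least $\frac12\bigl(\frac{\sqrt n+1}{\sqrt n-1}\bigr)^\ell\ge\frac12\exp(2\ell/\sqrt n)$. Hence $p(0)=1$ and $|p|\le\eta:=2\exp(-2n^{1/6})$ on $[1,n]$. It follows that
$$
\|p(O)E\Psi-q\Psi\|\le\eta .
$$
Newton's interpolation formula gives $p(O)=\sum_{|J|\le\ell}p_JO_J$, where $p_J$ is the $|J|$-th forward difference of $p$ at $0$. In particular $|p_J|\le2^\ell$.

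Put $\theta=2^{-n^{3/4}}$, and let $G$ be the spectral projection of $\cB(E)$ for $[0,\theta)$. Fix $J$ with $|J|\le\ell$, and let $v_{ab}$ be matrix units for $W^{\otimes J}$. Since
$$
\sum_{a,b}v_{ab}Ev_{ab}^*=1_J\otimes\Tr_JE\le\cB(E),
$$
we have $\|Gv_{ab}E\|\le\sqrt\theta$. We can write $O_J=\sum_{a,b}v_{ab}\otimes O_{ab}$ with contractions $O_{ab}$ on the purifying system. Thus $\|GO_JE\|\le(\dim W)^{2\ell}\sqrt\theta$, and
$$
q\,\|G\Psi\|\le\eta+\bigl(2(n+1)(\dim W)^2\bigr)^\ell\sqrt\theta .
$$
The right side decays faster than every power of $n$. So $1-G$ is a test, and $\cB(E)\ge\theta(1-G)$.
\end{proof}

The third lemma removes the correlation between two bipartite systems by permuting their copies independently.

\begin{lemma}\label{shuffle}
$F(\rho_{AB}\otimes\rho_{A'B'})\le F(\rho_{AA'BB'})+I(AB:A'B')$.
\end{lemma}

\begin{proof}
Write $U=AB$, $V=A'B'$ and $\tau=\rho_U\otimes\rho_V$. Let $\Sigma\ge T$ be optimal for $\rho=\rho_{UV}$. The group $\S_n\times\S_n$ acts on $U^{\otimes n}\otimes V^{\otimes n}$ by unitaries which are products across $AA':BB'$. Denote averaging over this group by a bar. Then $\overline\Sigma$ is separable, has the same trace as $\Sigma$, and dominates $\overline T$.

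Put $P=\Pi_U\otimes\Pi_V$ and
$$
\theta=(n\gamma_{UV}\Tr P)^{-1}\ge2^{-nI(U:V)-o(n)}.
$$
Let $G$ be the spectral projection of $\overline T$ for $[0,\theta)$. It commutes with the group, hence with $P$, and $GP$ is a projection commuting with the group. Therefore
$$
\Tr(PGTGP)=\Tr(GP\,\overline T)\le\theta\Tr P .
$$
By Lemma~\ref{small}, $E=1-G$ is a test for $\rho$. Also $\overline\Sigma\ge\theta E$.

We claim that $q=\Tr(\tau^{\otimes n}E)\ge n^{-O(1)}$. The projection $E$ lies in $\mathcal A_U\otimes\mathcal A_V$, where $\mathcal A_U$ and $\mathcal A_V$ are the algebras of invariant operators on $U$ and $V$. Each of these has the form $\bigoplus_\lambda M_{m_\lambda}(\mathbb C)$, so it acts faithfully on a space of dimension $n^{O(1)}$. The restriction of $\rho^{\otimes n}$ to $\mathcal A_U\otimes\mathcal A_V$ thus has mutual information $O(\log n)$. The product of its two marginals is the restriction of $\tau^{\otimes n}$. Monotonicity of relative entropy under the measurement $\{E,1-E\}$ gives
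$$
\Tr(\rho^{\otimes n}E)\log(1/q)-1\le O(\log n),
$$
and the claim follows.

By Lemma~\ref{blur}, the separable operator $\cB(\overline\Sigma)\ge\theta\,\cB(E)$ has level $-I(U:V)$ with respect to $\tau$. Its trace is at most $2^{nF(\rho)+o(n)}$.
\end{proof}

We can now produce many copies of $\rho_{AB}$ while paying for $\rho_{A'B'}$ only once.

\begin{proof}[Proof of Proposition~\ref{sep}]
The right side of the asserted inequality equals
$$
f:=S(A|A')+S(B|B')+I(AB:A'B').
$$
Put $\tau_m=\rho_{AB}^{\otimes m}\otimes\rho_{A'B'}$. Apply Lemmas~\ref{grow} and~\ref{shuffle} to the state $\rho_{AB}^{\otimes m}\otimes\rho_{AA'BB'}$, counting the $m$ additional copies of $A$ and $B$ as parts of $A'$ and $B'$ respectively. These independent copies do not change the three terms of $f$. We obtain $F(\tau_{m+1})\le F(\tau_m)+f$, and hence $F(\tau_m)\le F(\tau_0)+mf$.

Tracing out $A'B'$ preserves separability and the trace. By Lemma~\ref{contract}, it takes an operator of level $0$ for $\tau_m$ to one of level $S(A'B')\ge0$ for $\rho_{AB}^{\otimes m}$. So $F(\rho_{AB}^{\otimes m})\le F(\tau_m)$. Moreover $mF(\rho_{AB})\le F(\rho_{AB}^{\otimes m})$, because we can group $n$ factors into blocks of length $m$ and use the identity on the fewer than $m$ that remain. Altogether $F(\rho_{AB})\le f+F(\tau_0)/m$ for every $m$.
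\end{proof}

\section{From quantum states to random variables}\label{sec:classical}

Fix a state $\rho$ on $LR$ as in Theorem~\ref{main}. For $\alpha\subseteq[r]$ put
$$
M_\alpha=\sum_{i\in\alpha}S(L_i)-S(L_\alpha).
$$
Consider an array with $r$ rows and $k$ columns in which every entry of row $i$ is a copy of $L_i^{\otimes n}$. Each column is then a copy of $L^{\otimes n}$. We will prepare the rows independently, using only classical randomness to correlate the entries within a row. The aim is to pass a test in every column with nearly the probability of passing a single test.

\begin{proposition}\label{array}
There are states $\omega_1,\dots,\omega_r$, with $\omega_i$ on row $i$, which have the following properties.
\begin{enumerate}
\item Each $\omega_i$ is a finite convex combination of states that are products across the $k$ entries of the row.
\item The marginal of $\omega_i$ on each entry has norm at most $2^{-nS(L_i)+o(n)}$.
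\item If $T_1,\dots,T_k$ are tests on $L$, with $T_j$ acting on column $j$, then
$$
\Tr\Bigl[\Bigl(\bigotimes_i\omega_i\Bigr)\Bigl(\bigotimes_jT_j\Bigr)\Bigr]\ge2^{-n(M_{[r]}+(k-1)\Delta)-o(n)}.
$$
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Proposition~\ref{sep} with $A=L_i$, $B=R_i$, $A'=L_{[r]\setminus\{i\}}$ and $B'=R_{[r]\setminus\{i\}}$. It gives a separable operator $\Sigma_i$ on $L_iR_i$ of level $0$ with
$$
\Tr\Sigma_i\le2^{n(S(L_iR_i)+e_i)+o(n)}.
$$
These properties survive averaging over $\S_n$ and compressing by $\Pi_{L_i}\otimes\Pi_{R_i}$. So we may assume that $\Sigma_i$ is invariant and that $\Sigma_i=\sum_ya_{iy}\otimes b_{iy}$, where $a_{iy}\ge0$ is supported in $\Pi_{L_i}$ and $b_{iy}\ge0$ is supported in $\Pi_{R_i}$. Let $K_i=\Pi_{L_iR_i}\Pi_{L_i}$. Lemma~\ref{typical} gives
\begin{equation}\label{degrees}
\begin{split}
\|\Tr_{L_i}\Sigma_i\|&\le2^{n(S(L_i|R_i)+e_i)+o(n)},\\
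\|\Tr_{R_i}K_i\|&\le2^{nS(R_i|L_i)+o(n)}.
\end{split}
\end{equation}

Define a linear map from operators on one copy of $L_i$ to operators on two copies by
$$
\Phi_i(X)=\sum_y\Tr_{R_i}\bigl[b_{iy}\,K_i(X\otimes1_{R_i})K_i\bigr]\otimes a_{iy}.
$$
This map depends only on $K_i$ and $\Sigma_i$, not on the decomposition of $\Sigma_i$, so it is $\S_n$-equivariant. If $X\ge0$, then $\Phi_i(X)$ is a sum of tensor products of positive operators supported in $\Pi_{L_i}$. Also, by \eqref{degrees},
\begin{align*}
\Tr\Phi_i(X)&=\Tr\bigl[(\Tr_{L_i}\Sigma_i)\,K_i(X\otimes1)K_i\bigr]\\
&\le2^{n(d(L_i,R_i)+e_i)+o(n)}\Tr X.
\end{align*}

Put $\Omega_i^{1}=\Pi_{L_i}$, and obtain $\Omega_i^{j+1}$ from $\Omega_i^{j}$ by applying $\Phi_i$ to the last of its $j$ entries. By induction, $\Omega_i^k$ is a finite sum of products of positive operators supported in $\Pi_{L_i}$. It is invariant under the simultaneous action of $\S_n$ on all entries, and
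\begin{equation}\label{upper}
\Tr\Omega_i^k\le2^{n(S(L_i)+(k-1)(d(L_i,R_i)+e_i))+o(n)}.
\end{equation}

Now let $T_1,\dots,T_k$ be tests on $L$. Let $Y_j$ be the operator on $L$ obtained from $\bigotimes_i\Omega_i^j$ by multiplying with $T_1\otimes\dots\otimes T_{j-1}$ and tracing out the first $j-1$ columns. Write $K=\bigotimes_iK_i$ and $\Sigma=\bigotimes_i\Sigma_i$. The definition of the $\Phi_i$ gives
$$
Y_{j+1}=\Tr_R(Y_j'\,\Sigma),\qquad\text{where}\quad Y_j'=\Tr_L\bigl[T_j\,K(Y_j\otimes1_R)K\bigr].
$$
We regard all operators in these two formulas as operators on $LR$ or its subsystems, and take levels with respect to $\rho$. Then $K$ is a test, and $\Sigma$ and $Y_1=\bigotimes_i\Pi_{L_i}$ have level $0$. If $Y_j$ has level $a$, then Lemma~\ref{contract} shows that $Y_j'$ has level $a+S(L|R)$. A second application shows that $Y_{j+1}$ has level $a+d(L,R)$. So $Y_k$ has level $(k-1)d(L,R)$, and the same lemma yields
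\begin{equation}\label{lower}
\Tr\Bigl[\Bigl(\bigotimes_i\Omega_i^k\Bigr)\Bigl(\bigotimes_jT_j\Bigr)\Bigr]=\Tr(T_kY_k)\ge2^{n(S(L)+(k-1)d(L,R))-o(n)}.
\end{equation}

In particular $\Omega_i^k\ne0$ for large $n$, and we set $\omega_i=\Omega_i^k/\Tr\Omega_i^k$. Property (1) has been shown. Each marginal in (2) is an invariant state supported in $\Pi_{L_i}$, so Lemma~\ref{typical}(2) applies. Property (3) follows from \eqref{upper}, \eqref{lower} and the definition \eqref{Delta} of $\Delta$.
\end{proof}

The random variables we need are the classical labels of the rows, conditioned on passing all the tests.

\begin{proof}[Proof of Theorem~\ref{main}]
By the theorems of Sperner and Dilworth, the subsets of $[r]$ can be covered by $k$ chains $\mathcal F_1,\dots,\mathcal F_k$. Add $\emptyset$ and $[r]$ to each chain. Typical projections of nested systems commute, so
$$
T_j=\prod_{\alpha\in\mathcal F_j}\Pi_{L_\alpha}
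$$
is a projection and a test. Write the states of Proposition~\ref{array} as
$$
\omega_i=\sum_{x_i}\mu_i(x_i)\,\omega_{i1}(x_i)\otimes\dots\otimes\omega_{ik}(x_i),
$$
where $\mu_i$ is a strictly positive probability distribution on a finite set and the $\omega_{ij}(x_i)$ are states. Let $\mu=\mu_1\times\dots\times\mu_r$. For $x=(x_1,\dots,x_r)$ put
$$
p_j(x)=\Tr\Bigl[T_j\bigotimes_i\omega_{ij}(x_i)\Bigr]\in[0,1],
$$
and define
$$
Z=\E_\mu\prod_jp_j,\qquad \nu(x)=Z^{-1}\mu(x)\prod_jp_j(x).
$$
Let $(X_1,\dots,X_r)$ have distribution $\nu$. Denoting marginals by subscripts, put
$$
D_\alpha=D(\nu_\alpha\|\mu_\alpha),\qquad u_j=-\E_\nu\log p_j\ge0,\qquad \kappa=(k-1)\Delta.
$$
We will show that $D_\alpha$ is close to $nM_\alpha$ for every $\alpha$.

Since $Z$ is the trace in Proposition~\ref{array}(3), we have
\begin{equation}\label{total}
D_{[r]}+\sum_ju_j=-\log Z\le nM_{[r]}+n\kappa+o(n).
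\end{equation}
For bounds in the opposite direction we use the following consequence of Jensen's inequality: for probability distributions $\nu',\mu'$ and a function $g\ge0$ which is positive on the support of $\nu'$,
\begin{equation}\label{gibbs}
D(\nu'\|\mu')\ge\E_{\nu'}\log g-\log\E_{\mu'}g .
\end{equation}

Let $\alpha\in\mathcal F_j$. Since $T_j\le\Pi_{L_\alpha}$, the function
$$
g(x_\alpha)=\Tr\Bigl[\Pi_{L_\alpha}\bigotimes_{i\in\alpha}\omega_{ij}(x_i)\Bigr]
$$
dominates $p_j(x)$. By Lemma~\ref{typical}(1) and Proposition~\ref{array}(2), $\E_\mu g\le2^{-nM_\alpha+o(n)}$. So \eqref{gibbs} gives
\begin{equation}\label{below}
D_\alpha\ge nM_\alpha-u_j-o(n).
\end{equation}
We also have $T_j\le\Pi_L\Pi_{L_\alpha}$. By Lemma~\ref{typical}(3) and Proposition~\ref{array}(2), uniformly in $x_\alpha$,
\begin{align*}
\E_\mu[\,p_j\mid x_\alpha]&\le2^{n(S(L)-S(L_\alpha))-n\sum_{i\notin\alpha}S(L_i)+o(n)}\\
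&=2^{-n(M_{[r]}-M_\alpha)+o(n)}.
\end{align*}
Apply \eqref{gibbs} with $g=p_j$ to the conditional distributions given $x_\alpha$, and average over $\nu_\alpha$. The chain rule for relative entropy gives
$$
D_{[r]}-D_\alpha\ge n(M_{[r]}-M_\alpha)-u_j-o(n).
$$
Subtracting this from \eqref{total}, we get
\begin{equation}\label{above}
D_\alpha+\sum_{l\ne j}u_l\le nM_\alpha+n\kappa+o(n).
\end{equation}

The empty set belongs to every chain, and $k\ge2$. Hence \eqref{above} with $\alpha=\emptyset$ shows that $u_l\le n\kappa+o(n)$ for every $l$. Together, \eqref{below} and \eqref{above} now give
\begin{equation}\label{close}
|D_\alpha-nM_\alpha|\le n\kappa+o(n)\qquad\text{for all }\alpha\subseteq[r].
\end{equation}

Finally, $D_\alpha=-H(X_\alpha)-\sum_{i\in\alpha}\E_\nu\log\mu_i(X_i)$. As $c$ is balanced, it annihilates every function of the form $\alpha\mapsto\sum_{i\in\alpha}t_i$. Thus
$$
\sum_\alpha c_\alpha D_\alpha=-\sum_\alpha c_\alpha H(X_\alpha)\le0,\qquad
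\sum_\alpha c_\alpha M_\alpha=-\sum_\alpha c_\alpha S(L_\alpha).
$$
By \eqref{close}, it follows that $\sum_\alpha c_\alpha S(L_\alpha)\ge-\kappa\|c\|_1-o(1)$. Letting $n\to\infty$ gives the theorem.
\end{proof}

\section{Relation to Pippenger's question and to undecidability}\label{sec:cones}

We need one more classical fact. For a polymatroid $h$ on $[r]$, put
$$
h_i=h([r])-h([r]\setminus\{i\}),\qquad h^{\rm t}(\alpha)=h(\alpha)-\sum_{i\in\alpha}h_i .
$$
By submodularity, $h(\alpha\cup\{i\})-h(\alpha)\ge h_i$ for $i\notin\alpha$. So $h^{\rm t}$ is a tight polymatroid.

\begin{lemma}[Chan \cite{Chan}, Mat\'u\v s--Csirmaz \cite{MC}]\label{chan}
A polymatroid $h$ lies in $\cC_r$ if and only if it satisfies every balanced inequality that is valid on $\cC_r$. In particular, $h\in\cC_r$ if and only if $h^{\rm t}\in\cC_r$.
\end{lemma}

\begin{proof}
Chan's theorem states the following. If $\sum_\alpha c_\alpha h(\alpha)\ge0$ holds on $\cC_r$, then the numbers $w_i=\sum_{\alpha\ni i}c_\alpha$ are nonnegative, and the balanced inequality $\sum_\alpha c_\alpha h(\alpha)-\sum_iw_ih_i\ge0$ holds on $\cC_r$ as well. Since $h_i\ge0$ for polymatroids and $\cC_r$ is a closed convex cone, the first assertion follows. The second holds because balanced functionals agree on $h$ and $h^{\rm t}$.
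\end{proof}

\begin{proof}[Proof of Theorem~\ref{embed}]
If $h$ is the entropy vector of random variables $X_1,\dots,X_r$, then $\widehat h$ is the entropy vector of the diagonal state with $L_i=R_i=X_i$. Taking limits, $h\in\cC_r$ implies $\widehat h\in\cQ_{2r}$.

Conversely, let $\widehat h\in\cQ_{2r}$. At $\widehat h$ we have $d(L_i,R_i)=d(L,R)=0$ and $e_i=h_i=0$, so $\Delta=0$. The inequalities of Theorem~\ref{main} extend to $\cQ_{2r}$ by continuity. Hence $h$ satisfies every balanced inequality valid on $\cC_r$, and Lemma~\ref{chan} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{undec}]
Let $h\in\mathbb Z^{2^r}$ be given, where we may assume $r\ge2$. We can check whether $h$ is a polymatroid; if it is not, then $h\notin\cC_r$. Otherwise compute the double of $h^{\rm t}$, which is an integer vector. By Lemma~\ref{chan} and Theorem~\ref{embed}, it lies in $\cQ_{2r}$ exactly when $h\in\cC_r$. A decision procedure for the quantum cones would thus contradict Theorem~\ref{yashfe}. The other assertions follow from Remark~\ref{decide}.
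\end{proof}

\begin{proof}[Proof of Theorem~\ref{eight}]
Without the last term, \eqref{qzy} is the Zhang--Yeung inequality, which holds on $\cC_4$ by \cite{ZY}. In coordinates it reads
\begin{multline*}
3h(13)+3h(14)+3h(34)+h(23)+h(24)\\
-h(1)-2h(3)-2h(4)-h(12)-4h(134)-h(234)\ge0 .
\end{multline*}
It is balanced, with $\|c\|_1=22$. Since $k=6$, Theorem~\ref{main} gives \eqref{qzy}.

Let $v$ be the V\'amos polymatroid on $[4]$. It has value $2$ on singletons, value $3$ on all pairs except $\{1,2\}$, and value $4$ on $\{1,2\}$ and on all sets with at least three elements. It is tight, so $\Delta$ vanishes at $\widehat v\in\cP_8$. The displayed expression equals $33-34=-1$ at $v$. Hence $\widehat v$ violates \eqref{qzy}.

Suppose that $\cQ_N$ is polyhedral for some $N\ge8$. Then so is its coordinate projection $\cQ_8$. The map $h\mapsto\widehat{h^{\rm t}}$ is linear. By Lemma~\ref{chan} and Theorem~\ref{embed}, $\cC_4$ consists of those polymatroids which it sends into $\cQ_8$. So $\cC_4$ is polyhedral, contrary to the theorem of Mat\'u\v s \cite{Mat}.
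\end{proof}

The method doubles the number of parties, and new classical inequalities first occur for four variables. It therefore leaves the smallest cases open.

\begin{question}
Is $\cQ_N=\cP_N$ for $4\le N\le7$? Does \eqref{qzy} hold for all quantum states without the term $110\,\Delta$?
\end{question}

A positive answer to the second part would give $\cQ_4\ne\cP_4$.

\begin{thebibliography}{99}

\bibitem{AKLV} I. Arad, A. Kitaev, Z. Landau and U. Vazirani, \emph{An area law and sub-exponential algorithm for 1D systems}, arXiv:1301.1162.

\bibitem{BT} M. Berta and M. Tomamichel, \emph{Entanglement monogamy via multivariate trace inequalities}, Comm. Math. Phys. \textbf{405} (2024).

\bibitem{BCY} F. G. S. L. Brand\~ao, M. Christandl and J. Yard, \emph{Faithful squashed entanglement}, Comm. Math. Phys. \textbf{306} (2011), 805--830.

\bibitem{BCWZ} H. Buhrman, R. Cleve, R. de Wolf and C. Zalka, \emph{Bounds for small-error and zero-error quantum algorithms}, Proc. FOCS 1999, 358--368.

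\bibitem{CLW} J. Cadney, N. Linden and A. Winter, \emph{Infinitely many constrained inequalities for the von Neumann entropy}, IEEE Trans. Inform. Theory \textbf{58} (2012), 3657--3663.

\bibitem{Chan} T. H. Chan, \emph{Balanced information inequalities}, IEEE Trans. Inform. Theory \textbf{49} (2003), 3261--3267.

\bibitem{CDW} M. Christandl, B. Durhuus and L. H. Wolff, \emph{Tip of the quantum entropy cone}, Phys. Rev. Lett. \textbf{131} (2023), 240201.

\bibitem{CM} M. Christandl and G. Mitchison, \emph{The spectra of quantum states and the Kronecker coefficients of the symmetric group}, Comm. Math. Phys. \textbf{261} (2006), 789--797.

\bibitem{CSW} M. Christandl, M. B. \c Sahino\u glu and M. Walter, \emph{Recoupling coefficients and quantum entropies}, Ann. Henri Poincar\'e \textbf{19} (2018), 385--410.

\bibitem{FNT} T. Fritz, T. Netzer and A. Thom, \emph{Can you compute the operator norm?}, Proc. Amer. Math. Soc. \textbf{142} (2014), 4265--4276.

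\bibitem{GW} D. Gross and M. Walter, \emph{Stabilizer information inequalities from phase space distributions}, J. Math. Phys. \textbf{54} (2013), 082201.

\bibitem{MIP} Z. Ji, A. Natarajan, T. Vidick, J. Wright and H. Yuen, \emph{$\mathrm{MIP}^*=\mathrm{RE}$}, arXiv:2001.04383.

\bibitem{KW} M. Keyl and R. F. Werner, \emph{Estimating the spectrum of a density operator}, Phys. Rev. A \textbf{64} (2001), 052311.

\bibitem{KY} L. K\"uhne and G. Yashfe, \emph{On entropic and almost multilinear representability of matroids}, arXiv:2206.03465.

\bibitem{Lami} L. Lami, \emph{A solution of the generalized quantum Stein's lemma}, IEEE Trans. Inform. Theory \textbf{71} (2025).

\bibitem{LR} E. H. Lieb and M. B. Ruskai, \emph{Proof of the strong subadditivity of quantum-mechanical entropy}, J. Math. Phys. \textbf{14} (1973), 1938--1941.

\bibitem{LMRW} N. Linden, F. Mat\'u\v s, M. B. Ruskai and A. Winter, \emph{The quantum entropy cone of stabiliser states}, Proc. TQC 2013, 270--284.

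\bibitem{LW} N. Linden and A. Winter, \emph{A new inequality for the von Neumann entropy}, Comm. Math. Phys. \textbf{259} (2005), 129--138.

\bibitem{Mat} F. Mat\'u\v s, \emph{Infinitely many information inequalities}, Proc. ISIT 2007, 41--44.

\bibitem{MC} F. Mat\'u\v s and L. Csirmaz, \emph{Entropy region and convolution}, IEEE Trans. Inform. Theory \textbf{62} (2016), 6007--6018.

\bibitem{PHH} M. Piani, P. Horodecki and R. Horodecki, \emph{No-local-broadcasting theorem for multipartite quantum correlations}, Phys. Rev. Lett. \textbf{100} (2008), 090502.

\bibitem{Pip} N. Pippenger, \emph{The inequalities of quantum information theory}, IEEE Trans. Inform. Theory \textbf{49} (2003), 773--789.

\bibitem{Tar} A. Tarski, \emph{A decision method for elementary algebra and geometry}, 2nd ed., University of California Press, 1951.

\bibitem{YHW} D. Yang, M. Horodecki and Z. D. Wang, \emph{An additive and operational entanglement measure: conditional entanglement of mutual information}, Phys. Rev. Lett. \textbf{101} (2008), 140501.

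\bibitem{Yas} G. Yashfe, \emph{On the recognition problem for limits of entropy functions}, arXiv:2509.06302.

\bibitem{ZY} Z. Zhang and R. W. Yeung, \emph{On characterization of entropy function via information inequalities}, IEEE Trans. Inform. Theory \textbf{44} (1998), 1440--1452.

\end{thebibliography}

\end{document}
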